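\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\acts}{\curvearrowright}
\newcommand{\pmp}{p{$.$}m{$.$}p{$.$}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\Borel}{\mathcal{B}}
\newcommand{\sinv}{\mathscr{I}}
\newcommand{\sH}{\mathrm{H}}
\newcommand{\bh}{\bar{h}}
\newcommand{\given}{\mathbin{|}}

\begin{document}

\title{The addition formula for reduced Rokhlin entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Rokhlin entropy, Abramov--Rokhlin formula, Yuzvinsky formula, Haagerup property, random past, amalgamated product}
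\subjclass[2020]{37A35, 37A15}

\begin{abstract}
The reduced Rokhlin entropy of an action is the least Rokhlin entropy it can have relative to an independent action. We prove that this invariant satisfies an exact Abramov--Rokhlin addition formula for all actions of all groups built from groups with the Haagerup property by extensions and increasing unions. For these groups it is additive under direct products, satisfies the subgroup formula and a Yuzvinsky formula, and assigns to each Bernoulli shift the entropy of its base. We use the addition formula to show that the last property survives amalgamation over such groups. In particular, entropy classifies the Bernoulli shifts over Higman's group.
\end{abstract}
\maketitle

\section{Introduction}

Most computations in classical entropy theory rest on the addition formula of Abramov and Rokhlin \cite{AR}: the entropy of an action is the entropy of a factor plus the entropy relative to that factor. The formula holds for probability-measure-preserving ({\pmp}) actions of all countable amenable groups \cite{WZ}. Since the work of Bowen \cite{B10a,B10b} and Kerr--Li \cite{KL} there has been an entropy theory for non-amenable groups, but each of its invariants gives up part of the classical calculus. The f-invariant obeys an addition formula \cite{B10c}, but it is designed for free groups, requires a generator of finite entropy, and can be negative. Sofic entropy requires a sofic group, can be $-\infty$, and is not additive under direct products \cite{A16}. Rokhlin entropy, introduced by Seward \cite{S19a}, is non-negative and is defined for every action of every countable group, but for it the addition formula is available only as an inequality \cite{AS}. We show that a small change in the definition of Rokhlin entropy restores the equality for a large class of groups.

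Let $G \acts (X,\mu)$ be a {\pmp} action of a countably infinite group, and let $\sinv_G$ be its $\sigma$-algebra of invariant sets. For a partition $\xi$ and $T \subseteq G$ put $T \cdot \xi = \bigvee_{t \in T} t \cdot \xi$. Given a $G$-invariant $\sigma$-algebra $\cF$, the \emph{outer Rokhlin entropy} of $\cC \subseteq \Borel(X)$ relative to $\cF$ is
$$h_{G,\mu}(\cC \given \cF) = \inf \Big\{ \sH(\xi \given \cF \vee \sinv_G) : \xi \text{ countable, } \cC \subseteq G \cdot \xi \vee \cF \vee \sinv_G \Big\}.$$
The \emph{Rokhlin entropy} $h_G(X,\mu \given \cF)$ is the case $\cC = \Borel(X)$. We omit $\cF$ when it is trivial. Any addition formula with non-negative terms must measure the factor by an outer entropy, because the $2$-shift over a non-abelian free group factors onto the $4$-shift \cite{OW}.

In \cite{S16} Seward studied the effect of conditioning on an independent action $G \acts (Y,\nu)$. He proved that $h_G(X \times Y, \mu \times \nu \given \Borel(Y))$ decreases as $Y$ increases in the order of weak containment. For free $X$ he proved that it equals $h_G(X,\mu)$ when $Y$ is weakly contained in every free action. He drew attention to three problems: whether this equality holds for general $Y$, whether Rokhlin entropy is additive under direct products, and whether it scales by the index on passing to a finite-index subgroup. Instead of asking that $Y$ have no effect, we allow it the largest possible effect. Define the \emph{reduced Rokhlin entropy} by
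$$\bh_{G,\mu}(\cC \given \cF) = \inf_{G \acts (Y,\nu)} h_{G,\mu \times \nu}(\cC \given \cF \vee \Borel(Y)),$$
the infimum being over all {\pmp} actions of $G$. Put $\bh_G(X,\mu \given \cF) = \bh_{G,\mu}(\Borel(X) \given \cF)$. By \cite[Lemma 1.1]{S16}, when $X$ is aperiodic this last infimum is attained at any $Y$ that weakly contains all actions of $G$. By \cite[Theorem 1.2]{S16}, $\bh_G$ is the classical entropy for free actions of amenable groups.

Let $\cH$ be the smallest class of countable groups that contains the groups with the Haagerup property and is closed under extensions and countable increasing unions. It contains the amenable groups, the free groups, and the groups acting properly on CAT(0) cube complexes. It also contains many groups without the Haagerup property, such as $\Z^2 \rtimes \mathrm{SL}_2(\Z)$, and it contains all permutational wreath products of its members. Clause (i) below is our main result. No freeness, ergodicity or finiteness of entropy is assumed.

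\begin{thm} \label{intro:add}
Let $G \in \cH$ be infinite, let $G \acts (X,\mu)$ be a {\pmp} action, and let $\cA$, $\cC$, $\cF$ be $G$-invariant sub-$\sigma$-algebras.
\begin{enumerate}
\item[\rm (i)] We have
$$\bh_{G,\mu}(\cA \vee \cC \given \cF) = \bh_{G,\mu}(\cA \given \cF) + \bh_{G,\mu}(\cC \given \cA \vee \cF).$$
In particular $\bh_G(X,\mu) = \bh_{G,\mu}(\cA) + \bh_G(X,\mu \given \cA)$.
\item[\rm (ii)] Let $G \acts (X',\mu')$ be any extension of the factor associated to $\cF$, and let $\tilde\mu$ be the relatively independent joining of $\mu$ and $\mu'$ over that factor. Then $\bh_{G,\tilde\mu}(\cA \given \Borel(X')) = \bh_{G,\mu}(\cA \given \cF)$.
\item[\rm (iii)] For every standard probability space $(P,\lambda)$ we have $\bh_G(P^G,\lambda^G) = \sH(P,\lambda)$.
\end{enumerate}
\end{thm}

For these groups the three problems above therefore have positive answers with $\bh$ in place of $h$. The first is part of clause (ii), and the other two are in the next corollary. The corollary also gives a Yuzvinsky formula. The Yuzvinsky formula for sofic entropy, with the entropy of the quotient in place of its outer entropy, is false for non-amenable groups \cite{GS}.

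\begin{cor} \label{intro:laws}
Let $G \in \cH$ be infinite.
\begin{enumerate}
\item[\rm (i)] For any two {\pmp} actions, $\bh_G(X_1 \times X_2, \mu_1 \times \mu_2) = \bh_G(X_1,\mu_1) + \bh_G(X_2,\mu_2)$.
\item[\rm (ii)] If $\Gamma \leq G$ has finite index, then $\bh_\Gamma(X,\mu) = |G:\Gamma| \cdot \bh_G(X,\mu)$.
\item[\rm (iii)] If $G$ acts by continuous automorphisms on a compact metrizable group $H$, and $K$ is a closed invariant normal subgroup, then for the Haar measures
$$\bh_G(H,m_H) = \bh_G(K,m_K) + \bh_{G,m_H}(\Borel(H/K)).$$
\end{enumerate}
\end{cor}

The closest earlier results we know are Bowen's formula for the f-invariant \cite{B10c}, Hayes's work on relative and outer sofic entropy \cite{H21}, and the addition formula of Li and Liang for the mean length of modules over sofic groups \cite{LL}.

Say that a countably infinite group has \emph{full entropy} if it satisfies Theorem \ref{intro:add}.(iii). Since $\bh_G \leq h_G$, the ordinary Rokhlin entropy of each Bernoulli shift over such a group is the entropy of its base. Not every group has full entropy. Indeed, full entropy implies Gottschalk's surjunctivity conjecture \cite{S19b}, to which a counterexample was recently given \cite{OA1}. Our second theorem shows that the addition formula for a group $\Gamma$ is enough to amalgamate over $\Gamma$.

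\begin{thm} \label{intro:tree}
Let $G$ be a countably infinite group acting on a tree without inversions. If every edge stabilizer lies in $\cH$ and every infinite vertex stabilizer has full entropy, then $G$ has full entropy.
\end{thm}

\begin{cor} \label{intro:bern}
Let $G$ be an infinite subgroup of a group obtained from members of $\cH$ by finitely many amalgamated products and HNN extensions over subgroups in $\cH$. For example, $G$ may be an infinite amalgam of two members of $\cH$ over an arbitrary common subgroup, or Higman's group \cite{Hi}. Then two Bernoulli shifts over $G$ are isomorphic if and only if their bases have equal entropy. Moreover $G$ is surjunctive, and its group algebra over every field is directly finite.
\end{cor}

Soficity plays no role in the proofs, and we do not know whether all of these groups are sofic. Our method does not reach infinite groups with property (T). We also do not know whether the addition formula itself passes to amalgams.

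The proof starts from Kieffer's random past \cite{Ki}, which Seward turned into an upper bound for Rokhlin entropy \cite[Theorem 7.1]{S16}. With an independent random order this bound is not an isomorphism invariant \cite[Lemma 7.4]{S16}. We order the group by a slowly varying Gaussian field, and we gradually move one partition ahead of the others. Information exchanged between two sites at a finite distance cancels by the chain rule. Information arriving from infinity is controlled by shifting the field near the identity while leaving it unchanged at infinity. This shift is borrowed from the work of Aizenman and Wehr on first-order phase transitions \cite{AW}. Decoding from thin, fully revealed slabs is the idea behind spatial coupling in coding theory \cite{KRU}, and a similar propagation appears in \cite{OA2}. Theorem \ref{intro:tree} adapts Bowen's splitting argument for the f-invariant \cite{B10a}.

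\section{Preliminaries}

Probability spaces are standard and null sets are ignored. We identify a partition with the $\sigma$-algebra it generates, and we regard $\sigma$-algebras of $X$ as $\sigma$-algebras of $X \times Y$. If $\xi$ is a partition of $X$ and $E \subseteq Y$, then $\xi[E]$ is the partition of $X \times Y$ into the sets $C \times E$ for $C \in \xi$, together with $X \times (Y \setminus E)$. The shift on $P^G$ is $(g \cdot x)(t) = x(g^{-1}t)$. Thus, if $P$ is finite and $\alpha$ is the \emph{canonical partition}, given by $x(1)$, then $g \cdot \alpha$ is given by $x(g)$.

We use standard properties of conditional Shannon entropy \cite{Do}: the chain rule, monotonicity, and convergence along increasing sequences of conditioning $\sigma$-algebras. We also use that $\sH(\alpha \given \beta \vee \cF)$ is continuous in $\alpha$ and $\beta$, among partitions with fixed finite sets of labels. The following is the sub-additivity of Rokhlin entropy.

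\begin{lem}[\cite{AS}; see {\cite[Lemma 2.4]{S16}}] \label{lem:sub}
Let $G \acts (X,\mu)$ be a {\pmp} action. Let $\cF$ and $\cF_1 \subseteq \cF_2 \subseteq \cdots$ be invariant $\sigma$-algebras, and let $\cF_0$ be trivial. If $\cC \subseteq \cF \vee \bigvee_n \cF_n$, then
$$h_{G,\mu}(\cC \given \cF) \leq \sum_{n \geq 1} h_{G,\mu}(\cF_n \given \cF_{n-1} \vee \cF).$$
\end{lem}

The quantity inside the infimum defining $\bh$ can only decrease when $Y$ is replaced by an extension. So countably many auxiliary actions can always be replaced by their product.

A countable group $Q$ has the \emph{Haagerup property} if there are positive definite functions $\varphi$ on $Q$ that satisfy $\varphi(1) = 1$, vanish at infinity, and converge pointwise to $1$ \cite{CCJJV}. After replacing $\varphi$ by $|\varphi|^2$ we may assume $0 \leq \varphi \leq 1$, and we always do so. Then $\varphi(q^{-1}) = \varphi(q)$, and there is a stationary centered Gaussian field $(f(q))_{q \in Q}$ with covariance $\E f(q) f(q') = \varphi(q^{-1}q')$.

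Whenever we condition a Gaussian field on the value of a non-degenerate linear functional, we mean the usual Gaussian conditional law.

\begin{lem} \label{lem:calc}
Let $(D_\omega)_{\omega \in \Omega_0}$ be a finite non-degenerate Gaussian vector, let $p_\omega$ be the density of $D_\omega$, and let $\Phi$ be a real function on the subsets of $\Omega_0$. For $a_\omega < b_\omega$ put $R = \{\omega : a_\omega < D_\omega < b_\omega\}$ and $\Psi(a,b) = \E\, \Phi(R)$. Let $\Delta_\omega = \Phi(R \setminus \{\omega\}) - \Phi(R \cup \{\omega\})$. Then $\Psi$ is smooth, and
$$\frac{\partial \Psi}{\partial a_\omega} = p_\omega(a_\omega)\, \E[\Delta_\omega \given D_\omega = a_\omega], \qquad \frac{\partial \Psi}{\partial b_\omega} = - p_\omega(b_\omega)\, \E[\Delta_\omega \given D_\omega = b_\omega].$$
\end{lem}

\begin{proof}
The function $\Psi$ is a finite linear combination of integrals of the Gaussian density over boxes. Differentiate these integrals in their endpoints.
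\end{proof}

\section{Chains of partitions}

We give a second description of reduced entropy, which also makes sense for finite groups.

\begin{defn}
Let $G$ be a countable group, $G \acts (X,\mu)$ a {\pmp} action, $\cF$ an invariant $\sigma$-algebra, and $\alpha$ a finite partition. A \emph{chain} for $\alpha$ consists of an auxiliary {\pmp} action $G \acts (Y,\nu)$ and finite partitions $\xi_1, \ldots, \xi_m$ of $X \times Y$ with $\xi_m = \alpha$. Write $\xi_{<j} = \xi_1 \vee \cdots \vee \xi_{j-1}$. For $W \subseteq G$, the \emph{$W$-cost} of the chain relative to $\cF$ is
$$\sum_{j=1}^m \sH(\xi_j \given W \cdot \xi_{<j} \vee \cF \vee \Borel(Y)).$$
Its \emph{cost} is its $G$-cost, which is the infimum of its $W$-costs over finite $W$. Let $e_G(\alpha \given \cF)$ be the infimum of the costs of all chains for $\alpha$. We write $e_{G,\mu}$ when the ambient action needs to be specified.
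\end{defn}

\begin{lem} \label{lem:basic}
Let $\alpha$ and $\beta$ be finite partitions.
\begin{enumerate}
\item[\rm (i)] $e_G(\alpha \given \cF) \leq \sH(\alpha \given \cF)$, with equality if $G$ is trivial. If $\alpha \subseteq G \cdot \beta \vee \cF$ then $e_G(\alpha \given \cF) \leq e_G(\beta \given \cF)$. In general
$$e_G(\alpha \vee \beta \given \cF) \leq e_G(\alpha \given \cF) + e_G(\beta \given G \cdot \alpha \vee \cF).$$
\item[\rm (ii)] If invariant $\sigma$-algebras $\cF_n$ increase to $\cF$, then $e_G(\alpha \given \cF_n)$ decreases to $e_G(\alpha \given \cF)$.
\item[\rm (iii)] Passing to an extension of $X$ does not increase $e_G(\alpha \given \cF)$. For every action $(Y,\nu)$ we have $e_{G,\mu \times \nu}(\alpha \given \cF \vee \Borel(Y)) = e_{G,\mu}(\alpha \given \cF)$.
\item[\rm (iv)] If $N \leq G$ and $\cF' \subseteq \cF$ is $N$-invariant, then $e_G(\alpha \given \cF) \leq e_N(\alpha \given \cF')$. Also $e_{gNg^{-1}}(g \cdot \alpha \given g \cdot \cF') = e_N(\alpha \given \cF')$ for $g \in G$.
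\item[\rm (v)] If subgroups $G_n$ increase to $G$, then $e_{G_n}(\alpha \given \cF)$ decreases to $e_G(\alpha \given \cF)$.
\item[\rm (vi)] Let $\sigma$-algebras $\cA_n \supseteq \alpha$, not necessarily invariant, increase to $\Borel(X)$. Then the infimum defining $e_G(\alpha \given \cF)$ may be restricted to chains whose terms all lie in $\cA_n \vee \Borel(Y)$ for some $n$.
\end{enumerate}
\end{lem}

\begin{proof}
(i). Use the one-term chain for the first bound. For trivial $G$ the cost of a chain is $\sH(\xi_1 \vee \cdots \vee \xi_m \given \cF \vee \Borel(Y)) \geq \sH(\alpha \given \cF)$. For the second claim, append $\alpha$ to a chain for $\beta$. For the third, list a chain for $\alpha$, then a chain for $\beta$, then $\alpha \vee \beta$, using the product of the two auxiliary actions.

(ii). The cost of each fixed chain converges.

(iii). Chains pull back to extensions, and conditioning on more does not raise their cost. Conversely, a chain on $X \times Y$ with auxiliary action $Y'$ is a chain on $X$ with auxiliary action $Y \times Y'$.

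(iv). The $G$-action co-induced from an auxiliary $N$-action factors $N$-equivariantly onto it. Pull the chain back along this map. For the second claim, translate the chain by $g$ and twist the auxiliary action by conjugation.

(v). One inequality is (iv). For the other, a chain for $G$ is a chain for $G_n$, and its cost for $G_n$ is at most its $W$-cost once $W \subseteq G_n$.

(vi). For finite $W$, the $W$-cost is continuous in the terms of the chain.
\end{proof}

By (iii), after choosing a chain we may replace $X$ by $X \times Y$ and $\cF$ by $\cF \vee \Borel(Y)$. We call this \emph{absorbing} the auxiliary action.

\begin{lem} \label{lem:equal}
If $G$ is infinite then $e_G(\alpha \given \cF) = \bh_{G,\mu}(\alpha \given \cF)$ for every finite partition $\alpha$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:sub}, the cost of any chain is at least $\bh_{G,\mu}(\alpha \given \cF)$. For the converse fix an action $Y$, put $\cF' = \cF \vee \Borel(Y)$, and let $\sinv_G$ refer to $X \times Y$. Let $\xi$ be a countable partition with $\alpha \subseteq G \cdot \xi \vee \cF' \vee \sinv_G$ and $c = \sH(\xi \given \cF' \vee \sinv_G) < \infty$. Given $\epsilon > 0$, choose first a finite coarsening $\xi'$ of $\xi$ and then a finite partition $\iota \subseteq \sinv_G$ so that
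$$\sH(\alpha \given G \cdot \xi' \vee \cF' \vee \iota) < \epsilon \quad \text{and} \quad \sH(\xi' \given \cF' \vee \iota) < c + \epsilon.$$
Adjoin the Bernoulli shift $[0,1]^G$ to $Y$, and let $E = \{z \in [0,1]^G : z(1) < \theta\}$. The translates of $E$ cover almost all of $[0,1]^G$, so $\iota \subseteq G \cdot \iota[E] \vee \Borel([0,1]^G)$. Hence the chain $\iota[E], \xi', \alpha$ has cost at most $\theta \sH(\iota) + c + 2\epsilon$. Let $\theta$ and then $\epsilon$ tend to $0$.
\end{proof}

We will prove the following three properties of a countable group $G$ by a simultaneous induction.
\begin{enumerate}
\item[(A)] For every action, every invariant $\cF$, and all finite partitions $\alpha$ and $\beta$,
$$e_G(\alpha \vee \beta \given \cF) = e_G(\alpha \given \cF) + e_G(\beta \given G \cdot \alpha \vee \cF).$$
\item[(R)] Let $G \acts (\tilde X, \tilde\mu)$ have a factor $(X,\mu)$. Let $\Sigma \subseteq \Borel(\tilde X)$ and $\cF \subseteq \Borel(X) \cap \Sigma$ be invariant $\sigma$-algebras. Suppose that $\Borel(X)$ and $\Sigma$ are independent over $\cF$ and generate $\Borel(\tilde X)$. Then $e_{G,\tilde\mu}(\alpha \given \Sigma) = e_{G,\mu}(\alpha \given \cF)$ for every finite partition $\alpha$ of $X$.
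\item[(B)] For every Bernoulli shift with finite base, the canonical partition $\alpha$ satisfies $e_G(\alpha) = \sH(\alpha)$.
\end{enumerate}
The trivial group has all three properties by Lemma \ref{lem:basic}.(i).

\begin{lem} \label{lem:count}
Let $N \leq G$ satisfy {\rm (B)}. Let $\alpha$ be the canonical partition of a Bernoulli shift $P^G$ with finite base, and let $Y$ be any $G$-action. Suppose that the finite set $U \subseteq G$ meets exactly $n$ cosets $Ng$. If $\Sigma \subseteq (G \setminus NU) \cdot \alpha \vee \Borel(Y)$ is an $N$-invariant $\sigma$-algebra, then in $P^G \times Y$ we have $e_N(U \cdot \alpha \given \Sigma) = n \sH(\alpha)$.
\end{lem}

\begin{proof}
As an $N$-action, $P^G \times Y$ is the product of $(P^n)^N$ with $P^{G \setminus NU} \times Y$. The partition $U \cdot \alpha$ generates the first factor, and $\Sigma$ lies in the second. Apply (B) and Lemma \ref{lem:basic}.(i),(iii).
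\end{proof}

\begin{lem} \label{lem:union}
Each of {\rm (A)}, {\rm (R)} and {\rm (B)} passes to increasing unions, and {\rm (B)} passes to subgroups. An infinite group satisfies {\rm (B)} if and only if it has full entropy.
\end{lem}

\begin{proof}
Let $G_n$ increase to $G$. If each $G_n$ satisfies (A), then Lemma \ref{lem:basic}.(iv) gives
$$e_{G_n}(\alpha \vee \beta \given \cF) = e_{G_n}(\alpha \given \cF) + e_{G_n}(\beta \given G_n \cdot \alpha \vee \cF) \geq e_G(\alpha \given \cF) + e_G(\beta \given G \cdot \alpha \vee \cF).$$
Now Lemma \ref{lem:basic}.(v),(i) gives (A) for $G$. Property (R) passes to the limit by Lemma \ref{lem:basic}.(v), and so does (B), using Lemma \ref{lem:count}. Property (B) passes to subgroups by Lemma \ref{lem:basic}.(iii),(iv).

Full entropy implies (B) by Lemma \ref{lem:equal}. Conversely, assume (B) and let $(P,\lambda)$ be any base. Let $\alpha \leq \alpha'$ be finite partitions of $P$, read at the identity coordinate. In the factor generated by $\alpha'$, which is a Bernoulli shift with finite base, we have
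$$e_G(\alpha) \geq e_G(\alpha') - \sH(\alpha' \given \alpha) = \sH(\alpha).$$
By Lemma \ref{lem:basic}.(vi) the same bound holds in $P^G$. So $\bh_G(P^G,\lambda^G) \geq \sup_\alpha \sH(\alpha) = \sH(P,\lambda)$. The reverse inequality is immediate.
\end{proof}

\section{Random pasts} \label{sec:past}

In this section and the next we fix a normal subgroup $N \lhd G$ with quotient $Q$, an action $G \acts (X,\mu)$, an invariant $\sigma$-algebra $\cF$, and finite partitions $\xi_1, \ldots, \xi_m$ of $X$. On a first reading one may take $N$ trivial, in which case $e_N$ is Shannon entropy.

Put $J = \{1, \ldots, m\}$, $\Omega = J \times Q$ and $o_j = (j,1)$. The group $Q$ acts on $\Omega$ by left multiplication in the second coordinate. For $\omega = (j,gN)$ let $\cX_\omega = (gN) \cdot \xi_j$, which is an $N$-invariant $\sigma$-algebra. For $S \subseteq \Omega$ let $\cX_S = \bigvee_{\omega \in S} \cX_\omega$, and define
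$$\rho(\omega \given S) = e_N(g \cdot \xi_j \given \cX_S \vee \cF) \in [0, \sH(\xi_j)].$$
By Lemma \ref{lem:basic}, this does not depend on the representative $g$, is $Q$-invariant, and is decreasing in $S$. It is also the infimum of its values on the finite subsets of $S$, and in particular it is Borel in $S$.

The next lemma is a version of \cite[Theorem 7.1]{S16} in which whole cosets are revealed at once.

\begin{lem} \label{lem:past}
Let $(T_\omega)_{\omega \in \Omega}$ be a $Q$-stationary random field with values in $\R \cup \{\infty\}$. If $T_{o_k} < \infty$ almost surely, then
$$e_G(\xi_k \given \cF) \leq \sum_{j \in J} \E \Big[ 1_{\{T_{o_j} < \infty\}} \cdot \rho\big(o_j \given \{\omega : T_\omega < T_{o_j}\}\big) \Big].$$
\end{lem}

\begin{proof}
Let $(Y,\nu)$ be the space of realizations of $T$, with $G$ acting through $Q$ by shifts. Fix $\epsilon > 0$. For a finite $K \subseteq Q$ containing $1$, and a non-decreasing map $\kappa : \R \to \{1, \ldots, n\}$ extended by $\kappa(\infty) = \infty$, put
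$$S_j(y) = \{\omega \in J \times K : \kappa(y(\omega)) < \kappa(y(o_j))\}.$$
Choose $K$ large. Then choose $\kappa$ so that, with high probability, it separates the distinct values of $y$ on $J \times K$. In this way we arrange that replacing $\{\omega : T_\omega < T_{o_j}\}$ by $S_j$ increases the right-hand side by less than $\epsilon$.

For $i \leq n$, $j \in J$ and $S \subseteq J \times K$ let $E(i,j,S) = \{y : \kappa(y(o_j)) = i, \ S_j(y) = S\}$. Let $\cF_i$ be generated by $\cF$, $\Borel(Y)$, and the $G$-translates of the partitions $\xi_j[E(i',j,S)]$ with $i' \leq i$. Then $\xi_k \subseteq \cF_n$. So Lemma \ref{lem:basic}.(i),(iii),(iv) gives
$$e_G(\xi_k \given \cF) \leq \sum_{i,j,S} e_N\big(\xi_j[E(i,j,S)] \given \cF_{i-1}\big).$$

Fix one term and write $E = E(i,j,S)$. This set is $N$-invariant. If $(j',gN) \in S$ and $y \in E$, then $g^{-1} \cdot y \in E(i',j',S')$ for some $i' < i$ and some $S'$. Hence on $X \times E$ the $\sigma$-algebra $\cF_{i-1}$ contains the restriction of $\cX_S \vee \cF$. Take an $N$-chain for $\xi_j$ with cost $c$ relative to $\cX_S \vee \cF$, and replace each of its terms $\zeta$ by $\zeta[E]$. The result is an $N$-chain for $\xi_j[E]$ with cost at most $\nu(E) c$ relative to $\cF_{i-1}$. So our term is at most $\nu(E) \rho(o_j \given S)$. Sum over $i,j,S$ and let $\epsilon \to 0$.
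\end{proof}

Now let $(Z_\omega)_{\omega \in \Omega}$ be a real-valued stationary field. We call $Z_\omega$ the \emph{level} of $\omega$. Fix $\ell > 0$, and let $L$ be uniform on $[\ell,2\ell]$ and independent of $Z$. For $t \in \R$ and $s \geq 0$ put
\begin{align*}
S(t,s) = {} & \{(j,q) : j < m, \ t - L < Z_{(j,q)} < t\} \\
& \cup \{(m,q) : t - L < Z_{(m,q)} < t + s\}.
\end{align*}
Thus all the partitions are known on a slab of thickness $L$, and the last partition is known for a further distance $s$. Define
\begin{equation} \label{eqn:AB}
A(s) = \E\, \rho\big(o_m \given S(Z_{o_m} - s, s)\big), \qquad B(s) = \sum_{j < m} \E\, \rho\big(o_j \given S(Z_{o_j}, s)\big).
\end{equation}
In each term the conditioning set excludes the point being measured, since the inequalities are strict.

\begin{lem} \label{lem:slab}
\begin{enumerate}
\item[\rm (i)] For every $\Lambda > 0$,
$$e_G(\xi_m \given \cF) \leq \frac{2\ell}{\Lambda} \sum_{j \in J} \sH(\xi_j) + \frac{1}{\Lambda} \int_0^\Lambda A(s) \, ds.$$
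\item[\rm (ii)] If $m \geq 2$, then $e_G(\xi_{m-1} \given G \cdot \xi_m \vee \cF) \leq B(s)$ for every $s \geq 0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i). Put $\Pi = \Lambda + 2\ell$. Let $\tau$ be uniform on $[0,\Pi)$ and independent of $Z$, and let $r_\omega \in [0,\Pi)$ be the residue of $Z_\omega - \tau$ modulo $\Pi$. Each $r_\omega$ is uniform and independent of $Z$. Set $T_\omega = Z_\omega$ if $r_\omega \geq \Lambda$ or $\omega \in \{m\} \times Q$, and set $T_\omega = \infty$ otherwise. Apply Lemma \ref{lem:past} with $k = m$.

The events $r_{o_j} \geq \Lambda$ contribute at most $(2\ell/\Pi) \sum_j \sH(\xi_j)$. The only other contribution comes from $j = m$ and $r_{o_m} = s < \Lambda$. In that case put $t = Z_{o_m} - s$. Every $\omega$ with level in $(t - 2\ell, t)$ has $r_\omega > \Lambda$. So $\{\omega : T_\omega < T_{o_m}\}$ contains $S(t,s)$ for every value of $L$. This contribution is therefore at most $\Pi^{-1} \int_0^\Lambda A(s) \, ds$.

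(ii). Apply Lemma \ref{lem:past} to $\xi_1, \ldots, \xi_{m-1}$ with $T = Z$, and with $G \cdot \xi_m \vee \cF$ in place of $\cF$. The $j$th term obtained is conditioned on at least as much as the $j$th term of $B(s)$.
\end{proof}

\section{Gaussian levels}

We keep the notation of Section \ref{sec:past} and write $\alpha = \xi_m$. Let $\varphi : Q \to [0,1]$ be a positive definite function with $\varphi(1) = 1$ that vanishes at infinity, and let $f$ be the associated Gaussian field. Let $(n_\omega)_{\omega \in \Omega}$ be independent standard Gaussians, independent of $f$. For $\delta, \sigma > 0$ we use the levels
\begin{equation} \label{eqn:Z}
Z_{(j,q)} = f(q) + j\delta + \sigma n_{(j,q)}.
\end{equation}

The following estimate is the heart of the paper. Its error term does not depend on $\varphi$, $\delta$, $\sigma$ or $\ell$.

\begin{lem} \label{lem:slide}
If $N$ satisfies {\rm (A)}, then for all $s \geq 0$
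$$A(s) + B(s) \leq A(0) + B(0) + s \cdot \sH(\alpha).$$
\end{lem}

\begin{proof}
Let $K \subseteq Q$ be finite and contain $1$. Define $A_K(s,L)$ and $B_K(s,L)$ as in \eqref{eqn:AB}, but with $L$ held fixed and each conditioning set intersected with $J \times K$. A bar will denote the average over $L \in [\ell,2\ell]$. As $K$ increases to $Q$, we have $\bar A_K(s) \to A(s)$ and $\bar B_K(s) \to B(s)$.

Apply Lemma \ref{lem:calc} to $A_K$. Here $\Omega_0 = (J \times K) \setminus \{o_m\}$, $D_\omega = Z_\omega - Z_{o_m}$ and $\Phi = \rho(o_m \given \cdot\,)$. The lower endpoints are $a_\omega = -s - L$. The upper endpoints are $b_{(j,q)} = -s$ for $j < m$, and $b_{(m,q)} = 0$. Put $u^K_\omega = -\partial \Psi / \partial b_\omega$ and $v^K_\omega = \partial \Psi / \partial a_\omega$. These are non-negative because $\Phi$ is decreasing, and
\begin{equation} \label{eqn:der}
\partial_s A_K = \sum_{j < m, \, q \in K} u^K_{(j,q)} - \sum_{\omega \in \Omega_0} v^K_\omega, \qquad \partial_L A_K = - \sum_{\omega \in \Omega_0} v^K_\omega.
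\end{equation}
Since $0 \leq A_K \leq \sH(\alpha)$, the second identity gives $\sum_\omega \bar v^K_\omega \leq \sH(\alpha)/\ell$. The first then gives a bound that is uniform in $K$:
\begin{equation} \label{eqn:crude}
\int_0^s \sum_{j < m, \, q \in K} \bar u^K_{(j,q)}(s') \, ds' \leq (1 + s/\ell) \cdot \sH(\alpha).
\end{equation}

Next we shift the field. We have $f = f(1) \varphi + f^\perp$, where $f^\perp$ is independent of the standard Gaussian $f(1)$. Replacing $f$ by $f - r\varphi$ adds $r(1 - \varphi(q))$ to $D_{(j,q)}$. We differentiate $\E\,\Phi(R)$ at $r = 0$ in two ways: by Lemma \ref{lem:calc}, and by changing variables in $f(1)$. This gives
$$\sum_{(j,q) \in \Omega_0} (1 - \varphi(q)) \big(u^K_{(j,q)} - v^K_{(j,q)}\big) = - \E\big[f(1) \Phi(R)\big] \leq \sH(\alpha).$$
Combining this with \eqref{eqn:der}, and using $0 \leq \varphi \leq 1$ and $u^K, v^K \geq 0$, we obtain
$$\partial_s A_K \leq \sH(\alpha) + \sum_{j < m, \, q \in K} \varphi(q) \, u^K_{(j,q)}.$$
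For $0 < \theta < 1$ the set $K_\theta = \{q : \varphi(q) \geq \theta\}$ is finite and symmetric. For $K \supseteq K_\theta$, the last inequality and \eqref{eqn:crude} yield
\begin{equation} \label{eqn:A}
\bar A_K(s) - \bar A_K(0) \leq \big(s + \theta(1 + s/\ell)\big) \sH(\alpha) + \int_0^s \sum_{j < m, \, q \in K_\theta} \bar u^K_{(j,q)}(s') \, ds'.
\end{equation}

Now apply Lemma \ref{lem:calc} to the $j$th term of $B_K$, with $D_\omega = Z_\omega - Z_{o_j}$. The only endpoints that depend on $s$ are $b_{(m,q)} = s$. Let $w^K_{(j,q)} \geq 0$ be minus the derivative of this term with respect to $b_{(m,q)}$. Discarding the indices $q \notin K_\theta$, we get
\begin{equation} \label{eqn:B}
\bar B_K(s) - \bar B_K(0) \leq - \int_0^s \sum_{j < m, \, q \in K_\theta} \bar w^K_{(j,q)}(s') \, ds'.
\end{equation}

It remains to compare the two integrands. For distinct $\omega, \omega' \notin S$ put
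$$I(\omega, \omega' \given S) = \rho(\omega \given S) - \rho(\omega \given S \cup \{\omega'\}).$$
Property (A) for $N$ says that $I$ is symmetric in $\omega$ and $\omega'$. Fix $j < m$ and $q \in Q$, and let $p$ be the density of $Z_{o_m} - Z_{(j,q)}$. This density is bounded, and by stationarity it is also the density of $Z_{(m,q^{-1})} - Z_{o_j}$. For fixed $s$ and $L$, Lemma \ref{lem:calc} and dominated convergence show that, as $K$ increases to $Q$,
\begin{align*}
u^K_{(j,q)} & \to p(s) \, \E\Big[ I\big(o_m, (j,q) \given S(Z_{(j,q)}, s)\big) \,\Big|\, Z_{o_m} - Z_{(j,q)} = s \Big], \\
w^K_{(j,q^{-1})} & \to p(s) \, \E\Big[ I\big(o_j, (m,q^{-1}) \given S(Z_{o_j}, s)\big) \,\Big|\, Z_{(m,q^{-1})} - Z_{o_j} = s \Big].
\end{align*}
Translating the second expression by $q$ and using the symmetry of $I$, we see that the two limits are equal. The convergence is bounded, so the integrals in \eqref{eqn:A} and \eqref{eqn:B} have the same limit. Add these two inequalities, let $K$ increase to $Q$, and then let $\theta \to 0$.
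\end{proof}

When $f$ varies slowly, the offsets $j\delta$ put the partitions in the order of the chain.

\begin{lem} \label{lem:choose}
Suppose that $N$ satisfies {\rm (A)} and that $Q$ has the Haagerup property. Put $c = \sum_j \sH(\xi_j \given G \cdot \xi_{<j} \vee \cF)$. For all $\ell, \epsilon > 0$ and all finite $V \subseteq Q$, the field \eqref{eqn:Z} can be chosen so that
\begin{equation} \label{eqn:main}
A(s) + B(s) \leq c + \epsilon + s \cdot \sH(\alpha) \quad \text{for all } s \geq 0,
\end{equation}
and so that, with probability at least $1 - \epsilon$, every $\omega \in J \times V$ satisfies $|Z_\omega - Z_{o_m}| < \ell$.
\end{lem}

\begin{proof}
Choose a finite $W \subseteq G$ with $\sum_j \sH(\xi_j \given W \cdot \xi_{<j} \vee \cF) < c + \epsilon/2$. Enlarge $V$ to contain the image of $W$, and put $\delta = \ell/(m+1)$. If $\sigma$ is small and $\varphi$ is close to $1$ on $V$, then with probability as close to $1$ as we please,
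$$\big| Z_{(i,q)} - Z_{o_j} - (i-j)\delta \big| < \delta \quad \text{for all } i,j \in J \text{ and } q \in V.$$
On this event $|Z_\omega - Z_{o_m}| < \ell$ for all $\omega \in J \times V$. Moreover $S(Z_{o_j},0)$ contains $\{1, \ldots, j-1\} \times V$, and so
$$\rho(o_j \given S(Z_{o_j},0)) \leq \sH(\xi_j \given W \cdot \xi_{<j} \vee \cF).$$
Off the event this term is at most $\sH(\xi_j)$. So we can arrange that $A(0) + B(0) \leq c + \epsilon$. Now apply Lemma \ref{lem:slide}.
\end{proof}

\section{The addition formula}

\begin{thm} \label{thm:ext}
Let $N \lhd G$, and suppose that $G/N$ has the Haagerup property. If $N$ satisfies {\rm (A)}, {\rm (R)} and {\rm (B)}, then so does $G$.
\end{thm}

\begin{proof}
(A). By Lemma \ref{lem:basic}.(i) only one inequality needs proof. Take a chain for $\alpha \vee \beta$ with cost $c$, absorb its auxiliary action, and append $\alpha$ at no cost. Thus $\xi_{m-1} = \alpha \vee \beta$ and $\xi_m = \alpha$. Choose the levels by Lemma \ref{lem:choose}, and average \eqref{eqn:main} over $s \in [0,\Lambda]$. The two parts of Lemma \ref{lem:slab} give
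$$e_G(\alpha \given \cF) + e_G(\beta \given G \cdot \alpha \vee \cF) \leq \frac{2\ell}{\Lambda} \sum_j \sH(\xi_j) + c + \epsilon + \Lambda \sH(\alpha).$$
Let $\epsilon$ and $\ell$ tend to $0$, then let $\Lambda$ tend to $0$, and take the infimum over chains.

(R). By Lemma \ref{lem:basic}.(iii) we have $e_{G,\tilde\mu}(\alpha \given \Sigma) \leq e_{G,\mu}(\alpha \given \cF)$. For the converse, take a chain $\xi_1, \ldots, \xi_m = \alpha$ on $\tilde X$ with cost $c$ relative to $\Sigma$. Absorb its auxiliary action into $\Sigma$, which preserves the hypotheses of (R). By Lemma \ref{lem:basic}.(vi) we may assume that every $\xi_j$ lies in $\zeta \vee \Sigma$ for one finite partition $\zeta \geq \alpha$ of $X$. Choose the levels for this chain by Lemma \ref{lem:choose}, and let $\tilde\rho$ and $\tilde A$ be the associated quantities.

Let $\cX_S$, $\rho$ and $A$ be the quantities defined, with the same levels, by the $m$ partitions $\zeta, \ldots, \zeta, \alpha$ of $X$ relative to $\cF$. For every $S \subseteq \Omega$, the $\sigma$-algebras $\Borel(X)$ and $\cX_S \vee \Sigma$ are independent over $\cX_S \vee \cF$. So (R) for $N$ gives
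$$\tilde\rho(o_m \given S) \geq e_{N,\tilde\mu}(\alpha \given \cX_S \vee \Sigma) = e_{N,\mu}(\alpha \given \cX_S \vee \cF) = \rho(o_m \given S).$$
Hence $A(s) \leq \tilde A(s) \leq c + \epsilon + s \sH(\alpha)$. Lemma \ref{lem:slab}.(i), applied in $X$, now gives
$$e_{G,\mu}(\alpha \given \cF) \leq \frac{2\ell}{\Lambda} \, m \sH(\zeta) + c + \epsilon + \Lambda \sH(\alpha).$$
Take limits as before.

(B). Let $\alpha$ be the canonical partition of a Bernoulli shift with finite base, and take a chain for $\alpha$ with cost $c$ and auxiliary action $Y$. By Lemma \ref{lem:basic}.(vi) we may assume that its terms lie in $W \cdot \alpha \vee \Borel(Y)$ for a finite $W \subseteq G$. Absorb $Y$, and apply Lemma \ref{lem:choose} with $V$ the image of $W^{-1}$ in $Q$.

With probability at least $1 - \epsilon$, the set $S = S(Z_{o_m} - \ell, \ell)$ contains no $(j,q)$ with $j < m$ and $q \in V$. It never contains $o_m$. On this event $\cX_S \subseteq (G \setminus N) \cdot \alpha \vee \Borel(Y)$, so $\rho(o_m \given S) = \sH(\alpha)$ by Lemma \ref{lem:count}. Therefore
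$$(1 - \epsilon) \sH(\alpha) \leq A(\ell) \leq c + \epsilon + \ell \sH(\alpha).$$
Letting $\epsilon$ and $\ell$ tend to $0$ gives $c \geq \sH(\alpha)$.
\end{proof}

\begin{cor} \label{cor:H}
Every group in $\cH$ satisfies {\rm (A)}, {\rm (R)} and {\rm (B)}.
\end{cor}

\begin{proof}
Call a countable group $Q$ \emph{admissible} if, whenever $G/N \cong Q$ and $N$ has the three properties, $G$ has them too. Groups with the Haagerup property are admissible by Theorem \ref{thm:ext}. By taking preimages in $G$, we see that admissibility is preserved by extensions and, using Lemma \ref{lem:union}, by increasing unions. So every $Q \in \cH$ is admissible. Now take $N$ trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:add}]
We first show that, for every invariant $\sigma$-algebra $\cA$,
\begin{equation} \label{eqn:sup}
\bh_{G,\mu}(\cA \given \cF) = \sup \{ e_G(\alpha \given \cF) : \alpha \subseteq \cA \text{ a finite partition} \}.
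\end{equation}
Lemma \ref{lem:equal} shows that the left side is at least the right. Conversely, let finite partitions $\alpha_n$ increase to $\cA$, with $\alpha_0$ trivial, and fix $\epsilon > 0$. For each $n \geq 1$, Lemma \ref{lem:equal} provides an auxiliary action which realizes $e_G(\alpha_n \given G \cdot \alpha_{n-1} \vee \cF)$ as an outer Rokhlin entropy to within $2^{-n}\epsilon$. Apply Lemma \ref{lem:sub} over the product of these actions, and then apply (A). We get
$$\bh_{G,\mu}(\cA \given \cF) \leq \epsilon + \sum_{n \geq 1} e_G(\alpha_n \given G \cdot \alpha_{n-1} \vee \cF) = \epsilon + \lim_{n \to \infty} e_G(\alpha_n \given \cF).$$
This proves \eqref{eqn:sup}.

For finite partitions $\alpha \subseteq \cA$ and $\beta \subseteq \cC$, property (A) gives
$$\bh_{G,\mu}(\cA \vee \cC \given \cF) \geq e_G(\alpha \vee \beta \given \cF) \geq e_G(\alpha \given \cF) + e_G(\beta \given \cA \vee \cF).$$
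Taking suprema gives one inequality in (i). The other is Lemma \ref{lem:sub}, applied over the product of two auxiliary actions. Clause (ii) follows from (R) and \eqref{eqn:sup}. Clause (iii) follows from (B) and Lemma \ref{lem:union}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:laws}]
(i). Put $\mu = \mu_1 \times \mu_2$. By Theorem \ref{intro:add}.(ii),
$$\bh_G(X_1,\mu_1) = \bh_{G,\mu}(\Borel(X_1) \given \Borel(X_2)) \leq \bh_{G,\mu}(\Borel(X_1)) \leq \bh_G(X_1,\mu_1).$$
Likewise $\bh_{G,\mu}(\Borel(X_2) \given \Borel(X_1)) = \bh_G(X_2,\mu_2)$. Now apply Theorem \ref{intro:add}.(i).

(ii). This clause holds for every infinite $G$ and follows from results of Seward. Let $\Delta$ be the normal core of $\Gamma$. By \cite[Lemmas 8.2 and 8.3]{S16}, an aperiodic $G$-action that factors onto $G/\Delta$ satisfies $h_\Gamma = |G:\Gamma| \cdot h_G$, relative to any $G$-invariant $\sigma$-algebra. Consider the free $G$-actions $Y$ that factor onto $G/\Delta$. Every $G$-action is a factor of such a $Y$. By co-induction, every $\Gamma$-action is a $\Gamma$-factor of such a $Y$. So both $\bh_G(X,\mu)$ and $\bh_\Gamma(X,\mu)$ may be computed using only these $Y$. Apply the quoted equality to $X \times Y$ relative to $\Borel(Y)$.

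(iii). The map $(x,k) \mapsto (xk,x)$ identifies $H \times K$ equivariantly with the relatively independent self-joining of $H$ over $H/K$. So two applications of Theorem \ref{intro:add}.(ii) give
$$\bh_G(H,m_H \given \Borel(H/K)) = \bh_G(H \times K, m_H \times m_K \given \Borel(H)) = \bh_G(K,m_K).$$
Now apply Theorem \ref{intro:add}.(i).
\end{proof}

\section{Groups acting on trees}

\begin{thm} \label{thm:tree}
Let a countable group $G$ act on a tree without inversions and with one orbit of edges. If the vertex stabilizers satisfy {\rm (B)} and the edge stabilizers satisfy {\rm (A)}, then $G$ satisfies {\rm (B)}.
\end{thm}

\begin{proof}
Fix an edge $\mathsf{e}$ with endpoints $v,w$ and stabilizer $\Gamma$. Let $\alpha$ be the canonical partition of a Bernoulli shift $P^G$ with finite base. Take a chain $\xi_1, \ldots, \xi_m = \alpha$ with auxiliary action $Y$. By Lemma \ref{lem:basic}.(vi) we may assume that each $\xi_j$ is measurable with respect to $\Borel(Y)$ and finitely many translates of $\alpha$. We must show that the cost of the chain is at least $\sH(\alpha)$. All entropies below are computed in $P^G \times Y$ and are conditioned on $\Borel(Y)$, which we drop from the notation.

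For a finite partition $\gamma$ and a vertex $x$, let $\cA_x(\gamma)$ be the join of the partitions $g \cdot \gamma$ over all $g$ with $x \in g\mathsf{e}$. This $\sigma$-algebra is $G_x$-invariant. If $v$ and $w$ lie in different orbits, then $\cA_v(\gamma) = G_v \cdot \gamma$ and $\cA_w(\gamma) = G_w \cdot \gamma$. In this case we put
$$\Theta(\gamma) = e_{G_v}(\gamma) + e_{G_w}(\gamma) - e_\Gamma(\gamma).$$
Otherwise fix $t$ with $tw = v$. Then $\cA_v(\gamma) = G_v \cdot (\gamma \vee t \cdot \gamma) = t \cdot \cA_w(\gamma)$, and we put
$$\Theta(\gamma) = e_{G_v}(\gamma \vee t \cdot \gamma) - e_\Gamma(\gamma).$$

We claim that if $\gamma \leq \gamma'$ and $x \in \{v,w\}$, then
\begin{equation} \label{eqn:split}
\Theta(\gamma') \leq \Theta(\gamma) + e_{G_x}(\gamma' \given \cA_x(\gamma)).
\end{equation}
In both cases, Lemma \ref{lem:basic}.(i),(iv) shows that passing from $\gamma$ to $\gamma'$ increases the vertex terms by at most
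$$e_{G_v}(\gamma' \given \cA_v(\gamma)) + e_{G_w}(\gamma' \given \cA_w(\gamma)).$$
By Lemma \ref{lem:basic}.(iv), each of these two summands is at most $e_\Gamma(\gamma' \given \Gamma \cdot \gamma)$. By (A) for $\Gamma$, this bound equals $e_\Gamma(\gamma') - e_\Gamma(\gamma)$. Applying it to the endpoint other than $x$ proves \eqref{eqn:split}. In particular, for every finite partition $\eta$,
\begin{equation} \label{eqn:new}
\Theta(\gamma \vee \eta) \leq \Theta(\gamma) + \sH(\eta \given \gamma).
\end{equation}

Let $M$ be the set of $g \in G$ for which $g\mathsf{e}$ meets $\mathsf{e}$. It is symmetric and generates $G$. Call a finite set $U \subseteq G$ \emph{connected} if it can be listed as $1 = u_0, u_1, u_2, \ldots$ with each $u_k$, $k \geq 1$, lying in $M u_i$ for some $i < k$. Every finite set is contained in a connected one. If $\eta \leq \gamma$ and $g \in M$, then $g \cdot \eta \subseteq \cA_x(\gamma)$ for an endpoint $x$ of $\mathsf{e}$. So \eqref{eqn:split} gives $\Theta(\gamma \vee g \cdot \eta) \leq \Theta(\gamma)$. By induction along the list,
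\begin{equation} \label{eqn:old}
\Theta(\gamma \vee U \cdot \eta) \leq \Theta(\gamma) \quad \text{whenever } \eta \leq \gamma \text{ and } U \text{ is connected}.
\end{equation}

Let $W$ be connected. Let $\gamma_0$ be trivial and put $\gamma_j = W \cdot \gamma_{j-1} \vee \xi_j$. By \eqref{eqn:old} and \eqref{eqn:new},
$$\Theta(\gamma_j) \leq \Theta(\gamma_{j-1}) + \sH(\xi_j \given W \cdot \xi_{<j}).$$
So $\Theta(\gamma_m)$ is at most the $W$-cost of the chain. We have $\alpha \leq \gamma_m$, and $\gamma_m \subseteq U \cdot \alpha \vee \Borel(Y)$ for some connected $U$. Hence \eqref{eqn:old} gives
$$\Theta(U \cdot \alpha) = \Theta(\gamma_m \vee U \cdot \alpha) \leq \Theta(\gamma_m).$$

Finally we compute $\Theta(U \cdot \alpha)$. Since $U$ is connected, the edges $u^{-1}\mathsf{e}$ with $u \in U$ form a finite subtree. Its edges correspond to the cosets $\Gamma g$ that meet $U$. In the first case its vertices correspond to the cosets $G_v g$ and $G_w g$ that meet $U$. In the second case they correspond to the cosets $G_v g$ that meet $U \cup tU$. The group $\Gamma$ satisfies (B), being a subgroup of $G_v$. So by Lemma \ref{lem:count}, $\Theta(U \cdot \alpha)$ is $\sH(\alpha)$ times the number of vertices of this subtree minus its number of edges. That is, $\Theta(U \cdot \alpha) = \sH(\alpha)$. Thus the $W$-cost of the chain is at least $\sH(\alpha)$ for every connected $W$, and therefore so is its cost.
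\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:tree}]
After passing to a countable invariant subtree, $G$ is the fundamental group of a countable graph of groups \cite{Se}. The vertex groups satisfy (B): the infinite ones by Lemma \ref{lem:union}, and the finite ones by Corollary \ref{cor:H}. The edge groups satisfy (A) by Corollary \ref{cor:H}. The fundamental group of a finite connected subgraph is built from vertex groups by finitely many amalgamated products and HNN extensions over edge groups. So it satisfies (B) by repeated use of Theorem \ref{thm:tree}. The group $G$ is an increasing union of such groups, and Lemma \ref{lem:union} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro:bern}]
By Corollary \ref{cor:H}, Theorem \ref{thm:tree} and Lemma \ref{lem:union}, $G$ has full entropy. Hence $h_G(P^G,\lambda^G) = \sH(P,\lambda)$ for every base, and isomorphic Bernoulli shifts have bases of equal entropy. The converse holds for every countably infinite group \cite{S22}. Seward showed in \cite{S19b} that if the uniform $k$-shift over $G$ has Rokhlin entropy $\log k$ for every $k$, then $G$ is surjunctive and its group algebras are directly finite.

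It remains to check the examples. The Haagerup property passes to subgroups, and by induction on its construction $\cH$ is closed under subgroups as well. This covers amalgams of two members of $\cH$. Higman's group is
$$\langle a,b,c,d \mid bab^{-1} = a^2, \ cbc^{-1} = b^2, \ dcd^{-1} = c^2, \ ada^{-1} = d^2 \rangle.$$
It is the amalgam of $\langle a,b,c \rangle$ and $\langle c,d,a \rangle$ over the free group $\langle a,c \rangle$. Each of these two groups is an amalgam of two solvable groups over $\Z$ \cite{Hi,Se}.
\end{proof}

\end{document}
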